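# Continuity of the percolation transition for spin systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Run a translation-invariant, finite-range spin system with positive flip rates on $\mathbb Z^d$, $d\ge2$, for a finite time from a Bernoulli product measure. We prove that the percolation probability of the resulting configuration is a continuous function of the rates, the time and the initial density. In particular, there is no infinite cluster at criticality. No monotonicity, correlation inequality or lattice symmetry beyond translations is assumed. For attractive systems we also prove exponential decay throughout the subcritical phase.

## 1. Introduction

Let $\Lambda_k(x)=x+[-k,k]^d\cap\mathbb Z^d$ and $\Lambda_k=\Lambda_k(0)$. Fix $d\ge2$ and a range $R$. Consider the process $\sigma_t\in\{0,1\}^{\mathbb Z^d}$ in which the spin at $x$ flips at rate $w(\sigma|_{\Lambda_R(x)})$, started from i.i.d. Bernoulli($\rho$) spins. Sites with spin $1$ are *open*. Let $\operatorname{rad}(x)$ be the largest $\ell^\infty$ distance from $x$ to a site of its open cluster, and put
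$$\theta(w,\rho,t)=\mathbb P(\operatorname{rad}(0)=\infty\text{ in }\sigma_t).$$

**Theorem 1.** *The function $\theta$ is continuous on $\{w>0,\ 0<\rho<1,\ 0\le t<\infty\}$. Every point where $\theta>0$ has a neighbourhood on which, with a uniform constant $C$,*
$$\mathbb P(L\le \operatorname{rad}(0)<\infty)\le C\exp(-L^{1/5})\qquad(L\ge1).\tag{1}$$

**Theorem 2.** *Suppose the system is attractive, with rates now allowed to vanish. Fix $t<\infty$ and let $\rho_c$ be the critical initial density. If $0<\rho<\rho_c$, then $\mathbb P(\operatorname{rad}(0)\ge L)$ decays exponentially in $L$.*

Thus, for Ising Glauber dynamics at any positive temperature, in any dimension and at any finite time, a percolation transition at $\rho_c\in(0,1)$ is continuous and sharp.

### Previous results

Alves, Amir, Baldasso and Teixeira [1] proved continuity and sharpness for Ising Glauber dynamics on $\mathbb Z^2$, with subcritical bound $\exp(-cL/\log^\varepsilon L)$. Baldasso [2] gave a general planar criterion for absence of percolation at criticality. Both works use planar duality, lattice symmetries and the FKG inequality. Among the open problems of [1] are the case $d\ge3$ (Problem 8), non-monotone dynamics (Problem 4) and exponential decay (Problem 1).

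For independent percolation, Kozma and Nitzan [3] reduced $\theta(p_c)=0$ to a connection inequality. The conjecture was settled in 2026 [4, 5]; see [6] for expositions and [7] for long-range models. The inequality extends to random-cluster measures with $q\ge1$ [8]. Its proofs use an exact spatial Markov property and conditional positive association, which are not available for the law of $\sigma_t$.

For dependent models in $d\ge3$, sharpness is known in important monotone cases [9, 10, 11]. Continuity is known for models with special structure, such as FK-Ising [12] and the metric-graph free field [13]. To my knowledge, Theorem 1 is new for Ising Glauber dynamics in every $d\ge3$, and for general non-attractive systems already in $d=2$. Its proof does not use the Kozma–Nitzan inequality.

Theorem 1 does not cover zero temperature, and the exponent in (1) is not optimal.

### Outline

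We write $\sigma_t$ as independent percolation in a random environment and assume that it percolates. We then alternate two statements over a sequence of scales.

* Any cluster that crosses a slab, however it arrived there, has a fixed chance of being about as large as a typical long cluster (Section 4). Crossing many slabs then makes the lower tail of the volume of a long cluster stretched-exponential.
* A lower tail this thin is impossible unless typical long clusters are much larger still (Section 5).

Volumes therefore grow faster than the volume of a box. A cluster that reaches distance $L$ then cannot fit inside $\Lambda_{2L}$.

Several ingredients are borrowed: seeds from [14], the ghost field from [15], the revealment argument from [16], and averaging over translations from [17]. The comparison between influences of different kinds of variables is in the spirit of [18, 19, 1].

## 2. Admissible models

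Let $\omega=(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d., and let the *environment* $\zeta\in\{0,1,*\}^{\mathbb Z^d}$ be a translation-equivariant function of $\omega$. Obtain $\sigma$ from $\zeta$ by replacing each $*$ with an independent Bernoulli($\rho$) *coin*. Given $\zeta$, the configuration $\sigma$ is an independent site percolation.

For a function $F$ of a configuration over a finite alphabet, let $|\nabla_AF|$ be the largest absolute value of an $|A|$-fold difference of $F$, taken with two symbols at each site of $A$. It does not depend on the configuration on $A$. For $f\in L^2(\omega)$, let $f=\sum_A f^A$ be its Efron–Stein decomposition. Define
$$[F]_k^2=\sum_{1\le|A|\le k}\mathbb E|\nabla_AF|^2,\qquad \|f\|_H^2=\sum_A|A|^3\,\mathbb E(f^A)^2 .$$

The model is **$\Gamma$-admissible** if $\rho\in[1/\Gamma,1-1/\Gamma]$ and the following hold.

* **(A1)** Given $\zeta$ off $x$, each value of $\zeta_x$ has probability at least $1/\Gamma$.
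* **(A2)** An algorithm, the same for all $x$ up to translation, finds $\zeta_x$ by querying $\omega$ on a random set $D_x$. Moreover $\mathbb P(D_0\not\subset\Lambda_k)\le\Gamma e^{-k/\Gamma}$, and $\mathbb E\exp(|\bigcup_{x\in A}D_x|/\Gamma)\le e^{|A|}$ for finite $A$.
* **(A3)** Every local $F$ satisfies $\operatorname{Ent}(F(\zeta)^2)\le\Gamma[F]_1^2$ and $\|F(\zeta)\|_H^2\le\Gamma[F]_3^2$.

Here $\operatorname{Ent}(Y)=\mathbb E[Y\log Y]-\mathbb EY\log\mathbb EY$. The logarithmic Sobolev inequality in (A3) implies the Poincaré inequality $\operatorname{Var}F\le\Gamma[F]_1^2$.

**Theorem 3.** *Suppose a $\Gamma$-admissible model percolates. Then (1) holds, with a uniform constant, for all $\Gamma$-admissible models whose law of $\sigma$ lies in a suitable weak neighbourhood of its law.*

Section 6 shows that the laws in Theorem 1 are admissible, with $\Gamma$ locally uniform in the parameters. This gives Theorem 1. Indeed, $\theta$ is the decreasing limit of the continuous functions $\mathbb P(\operatorname{rad}(0)\ge L)$, so it is continuous where it vanishes. Near any other point, the convergence is uniform by (1).

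Constants $c,C$ depend only on $d$ and $\Gamma$ until further notice. For an event $E$ of $\sigma$, write $q_E=\mathbb P(E\mid\zeta)$. Let $\partial_y$ denote the difference between the values at $\zeta_y=1$ and $\zeta_y=0$.

**Lemma 4.** *For a local function $g$ and a local event $E$ of $\sigma$,*
$$\big[\mathbb E(g\mid\zeta)\big]_3^2\le C\,\mathbb Eg^2,\qquad \sum_{y:\zeta_y=*}(\partial_yq_E)^2\le Cq_E^2\log(e/q_E).$$

*Proof.* The function $q=\mathbb E(g\mid\zeta)$ is multilinear when $*$ is read as $\rho$. Hence $|\nabla_Aq|=|\partial_Aq|$, where $\partial_A=\prod_{y\in A}\partial_y$. By (A1),
$$\mathbb E(\partial_Aq)^2\le\Gamma^{|A|}\,\mathbb E[(\partial_Aq)^2;\ \zeta\equiv*\text{ on }A].$$
When $\zeta\equiv*$ on $A$, the number $(\rho(1-\rho))^{|A|/2}\partial_Aq$ is a Fourier coefficient of $g$ as a function of the coins. Parseval's identity gives the first bound.

Let $Z$ be a linear combination of centred coins whose coefficients have $\ell^2$ norm one. Hoeffding's inequality gives $\mathbb E[Z1_E\mid\zeta]\le Cq_E\sqrt{\log(e/q_E)}$. Optimizing over $Z$ gives the second bound. ∎

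The next lemma says that an exploration cannot efficiently locate the places where a smooth function with small mean is large.

**Lemma 5.** *Let $f\ge0$ be a function of $\omega$, with translates $f_a$. Suppose an algorithm, possibly using independent randomness, queries $\omega$ on a finite set $Q$ and outputs a finite set $O$. Then*
$$\mathbb E\sum_{a\in O}f_a\le(\mathbb Ef+\|f\|_H)\,\mathbb E(|O|+|Q|).$$

*Proof.* Let $\mathcal F$ be the information seen by the algorithm. For $k\ge1$ put $h=\sum_{|A|=k}f^A$. Given $\mathcal F$, the unqueried variables are still i.i.d. As a function of them, $h$ has constant term $\mathbb E[h\mid\mathcal F]$ and degree-$k$ terms $f^A$ with $A\cap Q=\emptyset$. Orthogonality, followed by taking expectations, gives
$$\mathbb E\big(\mathbb E[h\mid\mathcal F]^2\big)\le\sum_{|A|=k}\mathbb E(f^A)^2\,\mathbb P(A\cap Q\ne\emptyset).$$
Summed over all translates of $h$, the right side is at most $k\,\mathbb Eh^2\,\mathbb E|Q|$. Minkowski's inequality, Cauchy–Schwarz and $\sum k^{-2}<2$ now yield
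$$\sum_a\mathbb E\big(\mathbb E[f_a\mid\mathcal F]-\mathbb Ef\big)^2\le2\|f\|_H^2\,\mathbb E|Q|.$$
Since $O$ is $\mathcal F$-measurable, one more application of Cauchy–Schwarz finishes the proof. ∎

**Lemma 6.** *Let $\sigma',\sigma''$ be independent samples of an independent site percolation, and fix a set of* green *sites. Let $W$ be the union of the open clusters of $\sigma''$ that contain a green site. Let $\tau$ equal $\sigma''$ on $W$, on its outer boundary and on the green sites, and equal $\sigma'$ elsewhere.*

*Then $\tau$ has the law of $\sigma'$, and $W$ is the union of its clusters containing a green site. Every other cluster of $\tau$ is open in $\sigma'$ and disjoint from $W$.*

*Proof.* The sites on which we use $\sigma''$ are exactly those revealed when exploring $W$. The remaining sites keep their product law. The revealed sites outside $W$ are closed. ∎

## 3. The induction

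Fix the percolating model of Theorem 3, and write $\theta>0$ for its percolation probability. We choose constants in the order
$$\delta,\quad m,\quad K,\quad\lambda,\quad\eta,\quad M,\quad M',\quad L_0 .$$
The numbers $\delta$ and $\eta$ are small, and the others are large integers. Section 4 determines $\delta$ and $K$, and Section 5 determines $\lambda$ and $\eta$. We require $M\ge\max(m,1/\eta)$.

Given $L$, call $x$ **good**, and denote this event by $G_x$, if:

* exactly one open cluster of the box $\Lambda_{M'}(x)$ joins $\Lambda_{2M}(x)$ to the boundary of that box;
* this cluster has at least $\theta|\Lambda_M|/2$ sites in $\Lambda_M(x)$, and each such site $y$ has $\operatorname{rad}(y)\ge L$.

**Proposition 7.** *If $L\ge L_0$ and a $\Gamma$-admissible model satisfies*
$$\mathbb P(\Lambda_m\not\leftrightarrow\partial\Lambda_{M'})\le\delta/4,\qquad\mathbb P(G_0^c)\le\eta,\tag{2}$$
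*then $\mathbb P(L\le\operatorname{rad}(0)<2L)\le\exp(-2L^{1/5})$.*

*Proof of Theorem 3.* The percolating model is ergodic and has finite energy. Its infinite cluster is therefore unique [20] and has density $\theta$. So $m,M,M'$ can be chosen such that it satisfies (2) for all $L$, with bounds $\delta/8$ and $\eta/4$.

The events in (2) are local. Hence all nearby models satisfy (2) at $L=L_0$, with $\eta/2$ in place of $\eta$. By Proposition 7, doubling $L$ increases $\mathbb P(G_0^c)$ by at most $|\Lambda_M|\exp(-2L^{1/5})$. For large $L_0$ these losses sum to less than $\eta/2$. The proposition thus applies at every scale $2^kL_0$, and summing its bounds gives (1). ∎

To prove Proposition 7, let $J$ be the least integer with $K^J\ge L^{1/4}$. For $0\le j\le J$ set
$$r_j=\lceil\sqrt L\rceil K^j,\qquad n_j=K^{5dj},\qquad \pi_j=4^je^{-L^{1/4}}.$$
Also set
$$\gamma=1-K^{-2/3},\qquad \alpha=1/(10d),\qquad L'=L^{5d}.$$

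Fix $z_0\in[-\infty,0]$, and let $\mathcal C[z]$ be the cluster of $0$ in $\{z_0\le y_1\le z\}$. For $z\ge0$, let $\mathrm{Thin}_j(z)$ be the event that $\mathcal C[z+r_j]$ reaches $\{y_1=z+r_j\}$, has at most $L'$ sites, and has fewer than $n_j$ sites in $\{y_1>z\}$. This event depends only on $\sigma$ in $\Lambda_{L'}\cap\{y_1\le z+r_j\}$.

We consider two statements. Each is understood to hold also with any of the $2d$ coordinate directions in place of $e_1$.

> **(T$_j$)** For all $z_0$ and $z$, and every event $B$ of $\sigma$ in $\Lambda_{L'}\cap\{y_1\le z\}$ with $\mathbb P(B)\ge\pi_j$, we have $\mathbb P(\mathrm{Thin}_j(z)\mid B)\le\gamma$.

> **(S$_j$)** If the sites of $\Lambda_m$ are declared open, their cluster in $\{|y_1|\le r_j\}$ has fewer than $Kn_{j+1}$ sites with probability at most $\delta$.

Statement (T$_0$) holds because $\mathrm{Thin}_0(z)$ is empty. The next two sections prove the following, for $j<J$ and under (2).

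**Proposition 8.** *(T$_j$) and (S$_j$) imply (T$_{j+1}$).*

**Proposition 9.** *(T$_0$), …, (T$_j$) imply (S$_j$).*

By successive conditioning, (T$_j$) gives
$$\mathbb P\Big(B\cap\bigcap_{i=0}^{k-1}\mathrm{Thin}_j(z+ir_j)\Big)\le\max(\gamma^k\mathbb P(B),\pi_j).\tag{3}$$
Let $h$ be a positive integer and let $\mathcal C$ be the cluster of $0$ in $\{|y_1|\le h\}$. Then (T$_j$) implies
$$\mathbb P(\operatorname{rad}(0)\ge h,\ |\mathcal C|<n_j)\le2d\big(\gamma^{\lfloor h/r_j\rfloor}+\pi_j\big).\tag{4}$$
Indeed, if $\mathcal C$ reaches a side of the slab, apply (3) in that direction with $z_0=-h$. Otherwise $\mathcal C$ is the whole cluster of $0$. It then reaches distance $h$ in another direction, and (3) applies with $z_0=-\infty$.

Propositions 8 and 9 give (T$_J$). We have $n_J\ge L^{5d/4}>|\Lambda_{2L}|$ and $r_J\le2KL^{3/4}$. So (4) with $h=L$ proves Proposition 7.

## 4. Crossing clusters are large: proof of Proposition 8

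Take $K$ divisible by $3$. Suppose that (T$_{j+1}$) fails for some $z_0,z,B$. Write $\mathbb P_B=\mathbb P(\cdot\mid B)$, $r=r_j$, $N=Kn_{j+1}$ and $\mathcal C=\mathcal C[z+Kr]$. Inside the slab $Z=\{z<y_1\le z+Kr\}$, consider the nested slabs
$$Z_i=\{z+(K/3-2i)r<y_1\le z+(2K/3+2i)r\},\qquad0\le i\le I=\lceil\log_2K\rceil.$$
Put $X=|\mathcal C\cap Z|$ and $X_i=|\mathcal C\cap Z_i|$ if $|\mathcal C|\le L'$. Otherwise set them all equal to $\infty$. For large $K$,
$$\mathbb P_B(X\ge n_{j+1})<K^{-2/3},\qquad\mathbb P_B(X_0\ge n_j)\ge1/4.\tag{5}$$
The first inequality is immediate from our assumption. For the second, note that $\mathrm{Thin}_{j+1}(z)\cap\{X_0<n_j\}$ forces $K/3$ consecutive $\mathrm{Thin}_j$ events. By (3), it has $\mathbb P_B$-probability at most $1/4$.

### Step 1. A slab and a volume at which the cluster is regular

Let $v=4^{1/\alpha}$. Choose integers $0\le i\le I$ and $1\le n\le vn_{j+1}$ maximizing
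$$2^{-i}n^\alpha\,\mathbb P_B(X_i\ge n),$$
and let $p=\mathbb P_B(X_i\ge n)$. Comparison with the pair $(0,n_j)$ gives
$$p\ge\tfrac14\,2^i(n_j/n)^\alpha\ge\tfrac1{16}\,2^iK^{-1/2}.\tag{6}$$
For large $K$, (5) and (6) imply $i<I$ and $n_j/v\le n<n_{j+1}$. By maximality, $\mathbb P_B(X_{i+1}\ge u)\le2p(n/u)^\alpha$ for all integers $1\le u\le vn$. With $\mathcal E=\{X_i\ge n,\ X_{i+1}<vn\}$, it follows that
$$\mathbb P_B(\mathcal E)\ge p/2,\qquad\mathbb E_B\min(X_{i+1},vn)\le vnp.\tag{7}$$

Explore $\mathcal C$ from the origin, one site at a time. Stop early upon finding $vn$ of its sites in $Z_{i+1}$, or more than $L'$ in total. On $\mathcal E$, this *stopped exploration* finds all of $\mathcal C$.

### Step 2. Many sites of the cluster have a favourable environment

Let $f$ be the conditional probability, given $\zeta$, of the event in (S$_j$). By (S$_j$), Lemma 4 and (A3),
$$\mathbb Ef+\|f\|_H\le C\sqrt\delta.$$
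Call $a$ *promising* if $f_a\le1/2$. We claim that
$$\mathbb E_B\big[\#\{a\in\mathcal C\cap Z_i: a\text{ is not promising}\};\ \mathcal E\big]\le C\sqrt\delta\,np.\tag{8}$$

We first truncate. Let $\ell=\lfloor r_0/4\rfloor$. Modify the algorithm for $\zeta_x$ so that it outputs $0$ instead of leaving $\Lambda_\ell(x)$, and mark the resulting objects with tildes. Let $\mathcal G$ be the event that:

* $D_x\subset\Lambda_\ell(x)$ for all $x\in\Lambda_{3L'}$;
* for every connected $A\subset\Lambda_{3L'}$ with $|A|\ge\ell$, the union of the sets $D_x$ over $A$ and its neighbours has size at most $C|A|$.

At most $C^k$ connected sets of size $k$ contain a given site. So (A2) gives $\mathbb P(\mathcal G^c)\le e^{-c\sqrt L}$. This is negligible even after multiplication by a power of $L$ and division by $\mathbb P(B)$.

The function $\tilde f$ depends only on $\omega$ in $\Lambda_{2L'}$. Comparing it with the conditional expectation of $f$ given these variables, we get
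$$\|\tilde f\|_H\le\|f\|_H+|\Lambda_{2L'}|^{3/2}\|\tilde f-f\|_2\le C\sqrt\delta,\qquad\mathbb E\tilde f\le2\delta .$$

Let $Y$ be the $(r+\ell)$-neighbourhood of $Z_i$. For $a\in Z_i$, the function $\tilde f_a$ depends only on $\omega|_Y$. Regard the coins and $\omega|_{Y^c}$ as external randomness. They determine whether $\tilde B$ occurs. If it does, run the stopped exploration on $\tilde\sigma$ and output the set $O$ of cluster sites found in $Z_i$. Otherwise do nothing.

Let $Q$ be the set of queries made in $Y$. The cluster sites found form a connected set containing the origin. So each component of their intersection with $Z_{i+1}$ that comes within distance $\ell+1$ of $Y$ has at least $\ell$ sites. On $\mathcal G$ we therefore have
$$|O|+|Q|\le C\,1_B\min(X_{i+1},vn).$$
Lemma 5 and (7) now give (8).

**Fix $\delta$** so that $C\sqrt\delta\le1/4$ in (8). This choice depends only on $d$ and $\Gamma$. By (7) and (8), the stopped exploration of $\sigma$ finds, in $\mathbb P_B$-expectation, at least $np/4$ promising sites of $Z_i$.

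### Step 3. Seeds

For $a\in Z_i$, let $E_a$ be the event that $a$ is promising and that the stopped exploration examines a site of $\Lambda_m(a)$. Then
$$\sum_a\mathbb P_B(E_a)\ge np/4,\qquad\sum_a1_{E_a}\le|\Lambda_{m+1}|vn .$$
The event $B\cap E_a$ depends only on the environment and the coins outside $\Lambda_m(a)$. Given it, (A1) shows that $\zeta\equiv1$ on $\Lambda_m(a)$ with probability at least $\Gamma^{-|\Lambda_m|}$. In that case $a\in\mathcal C\cap\mathcal A$, where
$$\mathcal A=\{a\in Z_i:\ \mathbb P(\text{the cluster of $a$ in $Z$ has at least $N$ sites}\mid\zeta)\ge1/2\}.$$
Define $\psi(u)=\mathbb E_B\min(1,|\mathcal C\cap\mathcal A|/u)$. We have shown that
$$\psi(n)\ge c_m\,p,\tag{9}$$
where $c_m>0$ does not depend on $K$.

### Step 4. Increasing the volume

Condition on $\zeta$ and on the coins in $\{y_1\le z\}$. This determines $B$ and $\mathcal A$, and leaves an independent percolation on $\{z_0\le y_1\le z+Kr\}$. Colour each site of $Z$ green independently with probability $1/N$, and apply Lemma 6.

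Each $a\in\mathcal A$ belongs to $W$ with probability at least $\frac12(1-e^{-1})\ge\frac14$. If $0\notin W$, then $\mathcal C(\tau)\subset\mathcal C(\sigma')\setminus W$. Since $W$ is independent of $\sigma'$, Jensen's inequality gives
$$\psi(u)\le\mathbb P_B(0\in W)+\psi(4u/3).$$
Both $\mathbb P_B(0\in W)$ and $\psi(N)$ are at most $\mathbb E_B\min(1,X/N)$, which is at most $K^{-2/3}+K^{-1}$ by (5). Also $N/n\le vK^{5d+1}$. Iterating from $u=n$ therefore yields
$$\psi(n)\le CK^{-2/3}\log K .$$
For large $K$, this contradicts (6) and (9). ∎

## 5. Typical clusters are larger still: proof of Proposition 9

In this section, constants may also depend on $\theta,\delta,m,K$. Put $r=r_j$ and $n=Kn_{j+1}$, and suppose that (S$_j$) fails, say in direction $e_1$.

### 5.1. Setting

Let $S=\{|y_1|\le r/2\}$ and $S'=\{|y_1|\le r/4\}$. Translations preserving $S$ are called *lateral*. Clusters are now taken within $S$, and a cluster is *big* if it has more than $|\Lambda_{M'}|$ sites.

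For $x\in S'$, let $\mathcal C_x$ be the union of the big clusters meeting $\Lambda_M(x)$. Define
$$\widehat{\mathcal C}_x=\{a:|\mathcal C_x\cap\Lambda_M(a)|\ge\theta|\Lambda_M|/2\},\qquad U_x=\{|\mathcal C_x|\le n\}.$$
The sets $\mathcal C_x$ and $\widehat{\mathcal C}_x$ are increasing in $\sigma$, and double counting gives
$$|\widehat{\mathcal C}_x|\le2|\mathcal C_x|/\theta.\tag{10}$$
If $x$ is good, then $\mathcal C_x$ is the unique big cluster meeting $\Lambda_{2M}(x)$, and it has at least $r/8$ sites. If $x,a\in S'$ are both good, then $a\in\widehat{\mathcal C}_x$ is equivalent to $\mathcal C_a=\mathcal C_x$.

If $x$ is good and $\Lambda_m(x)\leftrightarrow\partial\Lambda_{M'}(x)$, then $\mathcal C_x$ meets $\Lambda_m(x)$. Since $S\subset\{|y_1-x_1|\le r\}$, the failure of (S$_j$) and (2) imply
$$\mathbb P(U_x\cap G_x)\ge\delta/2\qquad(x\in S').\tag{11}$$
In particular $n\ge r/8$, so $n$ is as large as we wish.

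On the other hand, for $1\le\mu\le\lambda$ and $r/\lambda\le h\le r/8$,
$$\mathbb P\big(G_x,\ |\mathcal C_x\cap\{|y_1-x_1|\le h\}|\le n/\mu\big)\le C\exp(-c\mu^{2\alpha}h/r)+\eta.\tag{12}$$
To see this, we may assume $\mu>K^{5d+1}$. Take the least $i\le j$ with $n_i>n/\mu$, so that $r/r_i\ge c\mu^{2\alpha}$. On the event in (12), at least $\theta|\Lambda_M|/2$ sites of $\Lambda_M(x)$ satisfy the translate of the event in (4), with index $i$ and half-width $\lfloor h/2\rfloor$. Markov's inequality gives (12).

We will show that (11) and (12) are incompatible. Set
$$T=(\log\lambda)^2,\qquad\varepsilon=e^{1-T^2},\qquad u_x=\mathbb P(U_x\mid\zeta),\qquad q_{x,a}=\mathbb P(U_x,\ a\notin\widehat{\mathcal C}_x\mid\zeta).$$
Below, $o(1)$ denotes a quantity that tends to zero with $\eta$ for fixed $\lambda$, uniformly in all later choices.

### 5.2. The environment rarely makes a connection almost certain

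**Lemma 10.** *For every $x\in S'$,*
$$\sum_{a\in S'}\mathbb P(u_x\ge\lambda^{-2},\ q_{x,a}\le\varepsilon)\le n\lambda^{-3}.$$

*Proof.* Write $u=u_x$, $q_a=q_{x,a}$ and $E_a=U_x\cap\{a\in\widehat{\mathcal C}_x\}$, so that $q_a=u-q_{E_a}$. The events $U_x$ and $E_a$ are local. Put
$$\chi(q)=\min\big(T,\sqrt{\log(e/q)}\big),\qquad\Phi_a=\chi(q_a)-\chi(u)\ge0 .$$
The event in the lemma implies $\Phi_a\ge3T/4$.

If $\Phi_a\ge1$, then $u>0$ and $q_a/u\le e^{-\Phi_a^2}\le1/2$. By (10), $\sum_aq_{E_a}\le2nu/\theta$. Hence, for every $\zeta$,
$$\#\{a:\Phi_a\ge1\}\le4n/\theta.\tag{13}$$
Harris's inequality for the coins also gives
$$\mathbb P(a\notin\widehat{\mathcal C}_x\mid\zeta)\le q_a/u\le e^{-\Phi_a^2}\qquad\text{when }\Phi_a\ge1.\tag{14}$$
If $\mathbb P(U_x)<\lambda^{-6}$, the lemma follows from (13) and Markov's inequality. So assume $\mathbb P(U_x)\ge\lambda^{-6}$.

*Step 1: single sites rarely have a large effect.* Let $E$ be $U_x$ or some $E_a$. For $1\le k\le M$, the event $E$ agrees with its translate by $ke_2$ whenever $x,a,x+ke_2,a+ke_2$ are good. Lemma 4, applied to the difference of the two indicators, gives
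$$\mathbb E(\partial_yq_E)^2\le2\,\mathbb E(\partial_{y-ke_2}q_E)^2+C\eta .$$
Average over $k$, and use Lemma 4 and $M\ge1/\eta$. We obtain $\mathbb E(\partial_yq_E)^2\le C\eta$ for every $y$.

Let $\kappa=\varepsilon/100$ and $F=(|\partial_yq_E|-\kappa/2)_+$. Then $\mathbb P(F>0)=o(1)$. By Jensen's inequality and (A3),
$$\mathbb EF^2\,\log\frac1{\mathbb P(F>0)}\le\operatorname{Ent}(F^2)\le\Gamma\sum_{y'\ne y}\mathbb E|\nabla_{\{y,y'\}}q_E|^2 .$$
Summing over $y$ and using Lemma 4 again,
$$\sum_y\mathbb P(|\partial_yq_E|\ge\kappa)\le o(1)\,\mathbb P(E).\tag{15}$$

Call $y$ *rough* for $a$ if $|\partial_yu|\ge\kappa$ or $|\partial_yq_{E_a}|\ge\kappa$. Let
$$\Delta_a=\sum_y\mathbb P(y\text{ is rough for }a,\text{ and }\Phi_a\ge1\text{ for some value of }\zeta_y).$$
By (10), (13) and (15),
$$\sup_a\Delta_a=o(1),\qquad\sum_a\Delta_a=o(1)\,n.\tag{16}$$

*Step 2: concentration of $\Phi_a$.* Suppose $\zeta_y=*$ and $y$ is not rough. Let $q$ be $u$ or $q_a$. If $q\le\varepsilon/2$, changing $\zeta_y$ does not change $\chi(q)$. Otherwise it changes $q$ by at most $q/25$, and so changes $\chi(q)$ by at most
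$$\frac{|\partial_yq|}{q\sqrt{\log(e/q)}}\le\frac1{25}.$$
By Lemma 4, the squares of these changes sum over $y$ to at most $C$.

For $k\ge2$, apply the Poincaré inequality to $\min(1,(\Phi_a-k)_+)$. Use (A1) to restrict the term indexed by $y$ to the event $\zeta_y=*$. This gives
$$\mathbb P(\Phi_a\le k)\,\mathbb P(\Phi_a\ge k+1)\le C\,\mathbb P(k-1\le\Phi_a\le k+2)+C\Delta_a .\tag{17}$$

Suppose first that $\mathbb P(\Phi_a\le T/2)\ge1/2$. For $k\ge T/2$, (17) gives
$$\mathbb P(\Phi_a>k+2)\le(1-c)\,\mathbb P(\Phi_a>k-2)+\Delta_a .$$
By iteration,
$$\mathbb P(\Phi_a\ge3T/4)\le Ce^{-cT}\,\mathbb P(\Phi_a\ge1)+C\Delta_a .$$
By (13) and (16), all such $a$ together contribute at most $n\lambda^{-3}/2$ to the sum in the lemma.

For the remaining $a$, the same iteration applied to the lower tail gives $\mathbb P(\Phi_a\le T/4)\le Ce^{-cT}+C\Delta_a$. By (14), these sites belong to
$$V=\{a\in S':\mathbb P(a\notin\widehat{\mathcal C}_x)\le\lambda^{-20}\}.$$

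*Step 3: $V$ is small.* The set $V$ is finite, by (10) and $\mathbb P(U_x)\ge\lambda^{-6}$. The function $\varrho(a,b)=\mathbb P(\mathcal C_a\ne\mathcal C_b)$ is a laterally invariant pseudometric on $S'$. It differs from $\mathbb P(b\notin\widehat{\mathcal C}_a)$ by at most $2\eta$, and $\varrho(x,x+e_2)\le2\eta$.

In a nonempty layer $V_z=V\cap\{y_1=z\}$, take $a$ and $a'$ with the largest and smallest second coordinates. Put $b=a-a'+e_2$. Then $b$ is lateral and $\varrho(x,x+b)\le C\lambda^{-20}$. The sets $V_z+kb$, $0\le k<\lambda^4$, are disjoint. Each of their points lies outside $\widehat{\mathcal C}_x$ with probability at most $C\lambda^{-16}\le\mathbb P(U_x)/2$. Summing over layers,
$$\tfrac12\lambda^4|V|\,\mathbb P(U_x)\le\mathbb E[|\widehat{\mathcal C}_x|;U_x]\le2n\,\mathbb P(U_x)/\theta .$$
Hence $|V|\le n\lambda^{-3}/2$. ∎

### 5.3. Isolating a marked site

Mark each site of $S'$ independently with probability $\lambda/n$. By (12), the chance that a long cluster misses all nearby marks is stretched-exponentially small in $\lambda$. We will produce this event with far larger probability, by halving the number of marks in a cluster $O(\log\lambda)$ times.

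Set
$$I=\lceil2\log_2\lambda\rceil+1,\qquad h=r/(16I),\qquad\mu=T^{15d}.$$
Call two sites *near* if their first coordinates differ by at most $h$.

Given $\zeta$, take independent samples $\sigma^0,\dots,\sigma^I$. For each $1\le i\le I$, take an independent green set in $S$ of density $\mu^2/n$. Let $W_i$ be the union of the clusters of $\sigma^i$ that meet it. Put $\tau^0=\sigma^0$, and construct $\tau^i$ by Lemma 6 in $S$, with $\sigma'=\tau^{i-1}$ and $\sigma''=\sigma^i$. Sites outside $S$ are left unchanged. Each pair $(\zeta,\tau^i)$ has the law of $(\zeta,\sigma)$.

Say that $y$ is *hit* at step $i$ if a big cluster contained in $W_i$ meets $\Lambda_M(y)$. By Lemma 6,
$$y\text{ is not hit at step }i\quad\Longrightarrow\quad\mathcal C_y(\tau^i)\subset\mathcal C_y(\tau^{i-1})\setminus W_i.\tag{18}$$

Choose $x$ uniformly from $\{ke_1:|k|\le r/16\}$. Let $\Omega_0$ be the event that $U_x\cap G_x$ holds in $\sigma^0$. Let $X_0$ be the set of marks in $\mathcal C_x(\sigma^0)$. The points of $X_0\cup\{x\}$ are called *terminals*.

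**Terminals are typical.** Let $(F_y)_{y\in S'}$ be a laterally covariant family of events, independent of $x$, such that $F_y$ does not depend on whether $y$ is marked. Then
$$\mathbb P(\Omega_0,\ F_y\text{ holds for some terminal }y)\le C\lambda\sup_y\mathbb P(F_y).\tag{19}$$
Indeed, by (10), for each $y$ there are at most $2n/\theta$ sites $x'\in S'$ such that $U_{x'}\cap G_{x'}$ holds and $y\in\mathcal C_{x'}$. Exchanging the sums over $x'$ and $y$, using lateral invariance, gives
$$\mathbb E\big[\#\{y\in\mathcal C_x(\sigma^0)\cap S':F_y\};\ \Omega_0\big]\le Cn\sup_y\mathbb P(F_y).$$
Multiplying by $\lambda/n$ and adding the term $y=x$ proves (19).

Let $\Omega_1$ be the event that $\Omega_0$ holds, $|X_0|\le\lambda^2$, and every terminal $y$ is good in $\sigma^0$ and satisfies:

* (a) $u_y\ge\lambda^{-2}$;
* (b) $q_{y,a}>\varepsilon$ for every mark $a\ne y$;
* (c) $\mathbb P(G_y^c\cup\{|\mathcal C_y|\le n/\mu\}\mid\zeta)\le\varepsilon^2$.

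On $\Omega_0$, a terminal $y$ that is good in $\sigma^0$ has $\mathcal C_y=\mathcal C_x$, and so satisfies $U_y$. For fixed $y$, each of the following events has probability at most $\lambda^{-2}$:

* $y$ is not good, by (2);
* $U_y$ holds but (a) fails, by the definition of $u_y$;
* (a) holds but (b) fails, by Lemma 10;
* (c) fails, by (12) with half-width $r/8$, the identity $\mu^{2\alpha}=T^3$ and Markov's inequality.

Also $\mathbb E[|X_0|;\Omega_0]\le\lambda$. So (11) and (19) give $\mathbb P(\Omega_1)\ge\delta/4$ for large $\lambda$.

**Halving.** Condition on $\zeta,\sigma^0,x$ and the marks, and assume $\Omega_1$. Starting from $x^0=x$ and $X_0$, we try to construct terminals $x^i$ and sets $X_i\subset X_0$ such that:

* neither $x^i$ nor any point of $X_i$ is hit at steps $1,\dots,i$;
* every point of $X_0\setminus X_i$ is hit at one of these steps;
* $|X_i|\le2^{-i}\lambda^2$ and $|x^i_1|\le r/16+ih$.

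We stop, successfully, when no point of $X_i\setminus\{x^i\}$ is near $x^i$. If every step works, this happens at some $i\le I$.

Suppose $a\in X_i\setminus\{x^i\}$ is near $x^i$, and consider the fresh sample $\sigma^{i+1}$. By (b) and (c), with probability at least $\varepsilon/2$ all terminals are good and $\mathcal C_a\ne\mathcal C_{x^i}$. So for one choice of $y\in\{x^i,a\}$, the decreasing event
$$\mathcal D=\big\{\#\{b\in X_i:\mathcal C_b\cap\mathcal C_y\ne\emptyset\}\le|X_i|/2\big\}$$
has probability at least $\varepsilon/4$. By Harris's inequality and (a), $\mathcal D\cap U_y$ has probability at least $\varepsilon\lambda^{-2}/4$. By (c), with probability at least $\varepsilon\lambda^{-2}/8$ it holds in addition that every terminal $b$ is good and has $|\mathcal C_b|>n/\mu$.

Given all this, the green set misses $\mathcal C_y$ with probability at least $e^{-2\mu^2}$. Independently, it meets every other cluster $\mathcal C_b$, $b\in X_i$, with probability at least $1-\lambda^2e^{-\mu}\ge1/2$. We can then take $x^{i+1}=y$, and let $X_{i+1}$ consist of the points of $X_i$ that are not hit. Thus each step works with conditional probability at least
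$$\nu=\varepsilon\lambda^{-2}e^{-2\mu^2}/16 .$$

**The contradiction.** Suppose we stop successfully at step $i$, and put $y=x^i$. Suppose also that all terminals are good in all of $\tau^0,\dots,\tau^I$. By (18),
$$\mathcal C_y(\tau^i)\subset\dots\subset\mathcal C_y(\tau^0)=\mathcal C_x(\sigma^0).$$
So any mark $b\in\mathcal C_y(\tau^i)$ lies in $X_0$. For $1\le k\le i$, goodness of $b$ gives $\mathcal C_b(\tau^k)=\mathcal C_y(\tau^k)$, which avoids $W_k$. Hence $b$ was never hit, and $b\in X_i$. Therefore $\mathcal C_y(\tau^i)$ contains no mark near $y$, other than possibly $y$ itself.

Let $F_y$ be the event that, for some $i\le I$, either

* $y$ is not good in $\tau^i$, or
* $|y_1|\le r/8$ and $\mathcal C_y(\tau^i)\setminus\{y\}$ contains no mark near $y$.

We have shown that the left side of (19) is at least $\delta\nu^I/4$ for this family.

To bound $\mathbb P(F_y)$, apply (12) with $\sqrt\lambda$ in place of $\mu$. A set of $n/\sqrt\lambda-1$ sites of $S'$ contains no mark with probability at most $Ce^{-\sqrt\lambda}$. So (19) gives
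$$\exp\big(-(\log\lambda)^C\big)\le\frac\delta4\,\nu^I\le C\lambda I\,\big(\eta+\exp(-c\lambda^\alpha/I)\big).$$
This is false if $\lambda$ is large and then $\eta$ is small. Proposition 9 follows, and with it Theorem 3. ∎

## 6. Spin systems are admissible

Constants in this section are uniform over compact sets of parameters $(w,\rho,t)$. Rescale time so that $c\le w\le1/2$. Each site has a rate-one Poisson clock. At a ring, the spin flips if an attached uniform variable is at most the current rate.

Give each site two further bits, a *flag* and a *label*, initially independent and fair. A ring at $x$ sets its flag to $1$, and labels never change. Let $\xi_s$ be the resulting process, with eight states per site, and let $\mu_s$ be its law. Let $\omega_x$ consist of $\xi_0(x)$ and the marked clock at $x$.

Put $\zeta_x=*$ if $x$ has label $1$ and all flags in $\Lambda_R(x)$ are $0$ at time $t$. Otherwise put $\zeta_x=\sigma_t(x)$. The spin at a $*$ site has been neither updated nor read. Given $\zeta$, these spins are therefore i.i.d. Bernoulli($\rho$), so $\sigma_t$ has the form required in Section 2.

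**Property (A2).** Compute $\zeta_x$ by following rings backwards in time. Starting from a set $A$, the number of sites queried is dominated by a continuous-time branching process with bounded offspring, started from $C|A|$ individuals and run for time $t$. The progeny of one individual has an exponential moment. Also $D_x\subset\Lambda_{R|D_x|}(x)$. This proves (A2).

We prove (A1) and (A3) on large tori, with uniform constants. They then pass to $\mathbb Z^d$, since local functions of $\zeta$ converge in $L^2$ and $\|\cdot\|_H$ is lower semicontinuous. Write $\phi$ for the map applied to $\xi$ by one ring. The symbol $\sum_\phi$ includes integration over the uniform variable.

**Lemma 11.** *For $s\le t$, changing $\xi$ at one site changes $\mu_s(\xi)$ by at most a constant factor. For $0<u\le t$, the transition kernel satisfies $p_u(\phi\xi,\cdot)\le(C/u)\,p_u(\xi,\cdot)$.*

*Proof.* Fix $x$. Let $p_u^x$ be the kernel of a modified process, in which rings at $x$ produce fair spins and other sites read the spin at $x$ as $0$. We show that
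$$c\,p_u^x\le p_u\le C\,p_u^x.\tag{20}$$

A *history* lists the ring times and the spin after each ring. Take as reference the law under which all rings have fair outcomes. The density of either process is a product of one factor per ring, each in $[1/b,b]$ for a constant $b>1$.

In either process, condition on both end states. Let $N_y$ count the rings at $y$, and let $N_y'$ count those in $\Lambda_R(y)\setminus\{y\}$. Given the other histories, the history at $y$ has the endpoint-conditioned reference law, tilted by a factor between $b^{-N_y-N_y'}$ and $b^{N_y+N_y'}$. Under that reference law, $N_y$ is dominated by one plus a Poisson($t$) variable. So for every $a>0$,
$$\mathbb E[e^{aN_y}\mid\text{end states and other histories}]\le C(a)\,b^{2N_y'}.$$
Apply Jensen's inequality with $a=4|\Lambda_R|\log b$. Conditionally on the end states, we get $\max_y\mathbb EN_y\le C+\frac12\max_y\mathbb EN_y$. These conditional means are therefore bounded.

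The log-likelihood ratio of the two processes is at most $C(N_x+N_x')$ in absolute value. Jensen's inequality under each of the two conditioned laws proves (20).

The kernel $p_u^x$ is the product of a kernel at $x$ and a kernel on the other sites. Started from the initial law, the kernel at $x$ gives each state probability at least $c$. Started from any state, it gives probability at least $cu$ to each state with the same label and with flag $1$. Both assertions follow from (20). ∎

**Property (A1).** To make $\zeta_x$ equal to $0$ or $1$, set its spin accordingly and set its label to $0$. To make it $*$, clear the flags in $\Lambda_R(x)$, set the label of $x$ to $1$, and set to $0$ the labels of the other non-$*$ sites of $\Lambda_{2R}(x)$. These changes involve boundedly many sites and preserve $\zeta$ off $x$. Lemma 11 gives (A1).

**A chain rule.** Let $\Psi$ be a map of configurations whose output at $y$ depends only on the input in $\Lambda_R(y)$. For $1\le|A|\le3$,
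$$|\nabla_A(F\circ\Psi)(\xi)|\le C\max_{A',\xi'}|\nabla_{A'}F(\xi')|.\tag{21}$$
Here $1\le|A'|\le|A|$, the sets $A$ and $A'$ are at Hausdorff distance at most $C$, and $\xi'$ agrees with $\Psi(\xi)$ outside $A+\Lambda_R$.

To prove this, group the points of $A$ by linking those whose $R$-neighbourhoods intersect. Different groups affect disjoint sets of outputs. The iterated difference within one group is a bounded sum of differences between two output configurations. Each of these telescopes into single-site differences. Expanding over the groups gives (21).

Write $[\,\cdot\,]_{k,s}$ for the seminorm under $\mu_s$. By (21) and (A1), $[F\circ\zeta]_{k,t}\le C[F]_k$. So it suffices to prove (A3) for functions $F$ of $\xi_t$.

**Propagation of differences.** For $s\le s'\le t$, let $F_s(\xi)$ be $F$ evaluated at time $s'$ when the process starts from $\xi$ at time $s$. This random function is independent of $\xi_s$. For $k\le3$ put $g(s)=\mathbb E[F_s]_{k,s}^2$. Then
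$$-g'(s)=\sum_{1\le|A|\le k}\sum_\phi\mathbb E\Big(|\nabla_A(F_s\circ\phi)(\xi_s)|^2-|\nabla_AF_s(\phi\xi_s)|^2\Big).$$
A term vanishes if the site of $\phi$ is farther than $R$ from $A$. By (21) and Lemma 11, the other terms total at most $Cg(s)$. Gronwall's lemma gives
$$\mathbb E[F_s]_{k,s}^2\le C[F]_{k,s'}^2.\tag{22}$$

We also have, for $1\le k\le3$,
$$\sum_\phi\ \sum_{0\le|A|\le k-1}\mathbb E_{\mu_s}|\nabla_A(F\circ\phi-F)|^2\le C[F]_{k,s}^2.\tag{23}$$
Indeed, if the site $x$ of $\phi$ is farther than $R$ from $A$, the difference is at most $|\nabla_{A\cup\{x\}}F|$. Otherwise, bound its two terms separately by (21) and Lemma 11.

**The bound on $\|\cdot\|_H$.** Let $f=F(\xi_t)$, and let $\mathsf D_z$ be the change caused by adding a marked ring $z$. Expand $f$ jointly in the Efron–Stein decomposition of $\xi_0$ and the Poisson chaos of the rings [21, Chapter 18]. A term of degree $i_0$ in $\xi_0$ and chaos order $j_0$ involves at most $i_0+j_0$ sites. The integrated square of $j$ operators $\mathsf D$ weights it by $j_0(j_0-1)\cdots(j_0-j+1)$. Consequently
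$$\|f\|_H^2\le C\sum_{1\le i+j\le3}\ \sum_{|A|=i}\int\mathbb E|\nabla_A\mathsf D_{z_1}\cdots\mathsf D_{z_j}f|^2\,dz_1\cdots dz_j,$$
where $\nabla_A$ acts on $\xi_0$.

Order the times of the added rings. Apply (23) at each of them, and (22) on the intervals in between. If $i=0$, start at the first added ring. Each use of (23) raises the order by one, so every term is at most $C[F]_{3,t}^2$.

**The logarithmic Sobolev inequality.** By approximation, assume $F>0$. Take $s'=t$ and let $h_s(\xi)=\mathbb EF_s(\xi)^2$. Differentiating $\mathbb E[(h_s\log h_s)(\xi_s)]$ gives
$$\operatorname{Ent}_{\mu_t}(F^2)=\operatorname{Ent}_{\mu_0}(h_0)+\int_0^t\sum_\phi\mathbb E\,\Theta\big(h_s(\xi_s),h_s(\phi\xi_s)\big)\,ds,$$
where
$$\Theta(a,b)=b\log(b/a)-b+a\le C\big(1+\log_+(b/a)\big)(\sqrt b-\sqrt a)^2 .$$
By Lemma 11, $h_s(\phi\xi)\le C\,h_s(\xi)/(t-s)$. By the triangle inequality in $L^2$ and (22), $[\sqrt{h_s}]_{1,s}^2\le C[F]_{1,t}^2$.

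The function $\log_+(C/(t-s))$ is integrable, and the product measure $\mu_0$ satisfies a logarithmic Sobolev inequality. Hence $\operatorname{Ent}_{\mu_t}(F^2)\le C[F]_{1,t}^2$. This proves (A3) and completes the proof of Theorem 1. ∎

## 7. The subcritical phase: proof of Theorem 2

Rescale time so that $w\le1/2$, and use the monotone graphical construction with rate-one clocks. Let $\omega_x$ consist of the initial spin and the marked clock at $x$.

Let $\top$ and $\bot$ be the values of $\omega_x$ with no rings and with initial spin $1$ and $0$, respectively. They have probabilities $\rho e^{-t}$ and $(1-\rho)e^{-t}$. Replacing $\omega_x$ by $\top$ can only increase $\sigma_t$, and replacing it by $\bot$ can only decrease it.

Put $\theta_n=\mathbb P(0\leftrightarrow\partial\Lambda_n)$. Let $I_x$ be the probability that this connection holds with $\omega_x=\top$ and fails with $\omega_x=\bot$. Then $I_x$ bounds the influence of resampling $\omega_x$. Russo's formula, applied given the clocks, yields
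$$\frac{d\theta_n}{d\rho}\ge e^{-t}\sum_xI_x .$$

For $1\le k\le n$, explore the clusters of $\partial\Lambda_k$ in $\Lambda_n$, computing each spin by following rings backwards. Let $\delta_x^k$ be the probability that $\omega_x$ is queried. The OSSS inequality ([22]; see [10] for countable product spaces) gives
$$\theta_n(1-\theta_n)\le\sum_x\delta_x^kI_x .$$

If $x$ is queried, there is an examined site $y$ and a self-avoiding chain $y=y^0,\dots,y^j=x$, with steps in $\Lambda_R$ and with rings at $y^0,\dots,y^{j-1}$ at decreasing times. A fixed chain has such rings with probability at most $t^j/j!$.

If all variables on the chain are replaced by $\top$, then $y\leftrightarrow\partial\Lambda_k$. This last event is independent of the variables on the chain. Its probability is at most $(\rho e^{-t})^{-j-1}\mathbb P(y\leftrightarrow\partial\Lambda_k)$. Summing over chains and over $k$,
$$\sum_{k=1}^n\delta_x^k\le C\sum_{i<n}\theta_i ,$$
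locally uniformly in $\rho\in(0,1)$. Since $1-\theta_n\ge(1-\rho)e^{-t}$, we obtain
$$\frac{d\theta_n}{d\rho}\ge c\,\frac{n}{\sum_{i<n}\theta_i}\,\theta_n .$$
By [9, Lemma 3.1], such an inequality on a compact interval yields a threshold below which $\theta_n$ decays exponentially and above which $\lim_n\theta_n>0$. On an interval contained in $(0,\rho_c)$, that threshold must be the right endpoint. ∎
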